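\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gap}{gap}

\title{Planar Optimal Transport in almost linear time,\\ using Anisotropic Stencils.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the geometric transportation problem: given $n$ points carrying integer supplies and demands, move the former to the latter at least cost. Unit masses give geometric bipartite matching. In the plane, the known algorithms of near linear complexity depend polynomially on $1/\ve$, where $\ve$ is the relative error. Those which are exact, or depend logarithmically on $1/\ve$, have time bounds of order $n^{3/2}$ or more.

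We present a deterministic algorithm, Optimal Transport using Anisotropic Stencils (OT-AS), of complexity $n^{1+o(1)}\log(2/\ve)$ in the plane, for polynomially bounded masses and for both the Euclidean and the squared Euclidean cost. For the squared cost and polynomially bounded integer coordinates, it finds an exact optimum in time $n^{1+o(1)}$. The method also gives the exponent $4/3$ in dimension three, and exact quadratic transport in almost linear time on cartesian grids of any fixed dimension. It repeatedly discretizes the reduced cost, which behaves like a strongly anisotropic Finsler metric, with stencils whose total size does not depend on the anisotropy.
\end{abstract}

\section*{Introduction}

The transportation cost between two weighted finite sets $A,B\subset\R^d$ is the least amount of work needed to carry the mass of $A$ onto $B$, when moving one unit from $a$ to $b$ costs $\|b-a\|^q$. The choice $q=1$ defines the Earth Mover's Distance, a standard tool in image retrieval \cite{RTG00}. The choice $q=2$ underlies least squares assignment and many applications of optimal transport to data analysis \cite{PC19}. With unit masses one obtains minimum cost bipartite matching. Its complexity in the plane has been an open question since the work of Vaidya \cite{V89}; see also Problem~6 of \cite{TOPP}, where it is discussed along with the non-bipartite version.

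The input has size $n:=\#A+\#B$, but the underlying flow problem has about $n^2$ arcs. The almost linear flow solvers \cite{CKLPPS22,BCK23} therefore take time $n^{2+o(1)}$ on it. Geometry has been exploited in two ways. Approximation schemes replace the cost with a sparse model of relative error $\ve$, and for $q=1$ they reach the complexity $n\,(\ve^{-1}\log n)^{\cO(1)}$ \cite{RA20,ACRX22,KNP19,FL23}. Augmenting path methods, accelerated with nearest neighbor structures, are exact or depend on $\log(1/\ve)$ only. To our knowledge, their exponent in $n$ has not been brought below $3/2$ \cite{SA12,S13}.

This paper shows that an almost linear dependence on $n$ and a logarithmic dependence on $1/\ve$ can be achieved together. The algorithm, called Optimal Transport using Anisotropic Stencils (OT-AS), approximates the \emph{reduced} cost $\|b-a\|^q+p(a)-p(b)$ attached to the current dual potential $p$. A crude approximation is enough, but the function to be approximated is very degenerate. If $q=1$ and $p=\pair{\omega}{\cdot}$, it is the asymmetric norm
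\begin{equation}\label{eq:randers}
\|u\|-\pair{\omega}{u},\qquad u:=b-a,
\end{equation}
whose anisotropy ratio is $(1+\|\omega\|)/(1-\|\omega\|)$. Optimal potentials have unit slope along the transport rays, so this ratio blows up as the algorithm converges.

We follow the way Mirebeau \cite{M14} handles such norms in the Fast Marching algorithm. He adapts the stencils to the norm at hand, and estimates their size on average only. This replaces a polynomial dependence on the anisotropy ratio with a polylogarithmic one. Our points do not lie on a lattice, so his arithmetic refinement is not available, and the constructions below are different. For planar Euclidean costs they use $\log^{\cO(1)}n$ arcs per point and per scale, on average, whatever the potential.

\section{The problem, the algorithm, and the main results}

A \emph{block network} is an acyclic directed graph on a set $V$ of $n$ nodes, whose arc set is a disjoint union of products $A\times B$, the \emph{blocks}. The arcs have costs $c(a,b)\geq0$, and the nodes have supplies $\mu(v)\in\Z$ of zero sum. We denote by $U\geq 1$ the sum of the positive supplies. A \emph{flow} is a non-negative function $P$ on the arcs such that outflow minus inflow equals $\mu(v)$ at each node $v$. We assume that a flow exists, and set
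\[
\OPT:=\min_P\pair Pc,\qquad \pair Pc:=\sum_{(a,b)}P(a,b)\,c(a,b).
\]
Since the graph is acyclic, every flow satisfies $\sum P(a,b)\leq nU$.

The \emph{geometric transportation problem} is the case of a single block. Here $A$ and $B$ are finite subsets of $\R^d$, the set $V$ is their disjoint union, $\mu$ is positive on $A$ and negative on $B$, and $c(a,b)=\|b-a\|^q$ for the Euclidean norm.

A potential $p:V\to\R$ is \emph{admissible} if the reduced cost
\[
r(a,b):=c(a,b)+p(a)-p(b)
\]
is non-negative on all arcs. Every flow satisfies $\pair Pr=\pair Pc+\sum_v\mu(v)p(v)$. The duality gap of an admissible potential is thus
\begin{equation}\label{eq:gap}
\gap(p):=\min_P\pair Pr=\OPT+\sum_v\mu(v)p(v)\geq0,
\end{equation}
and for every flow
\begin{equation}\label{eq:excess}
\pair Pc-\OPT=\pair Pr-\gap(p)\leq\pair Pr.
\end{equation}
The null potential is admissible, with gap $\OPT$. The next definition describes how a reduced cost is discretized at one scale.

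\begin{definition}\label{def:stencil}
Consider a block $A\times B$, an admissible potential, a threshold $h>0$, and $K\geq1$. A \emph{stencil system} of stretch $K$ is an acyclic directed graph on $A$, $B$ and some auxiliary nodes. No arc enters $A$, no arc leaves $B$, and paths have at most four arcs. We say that $a\in A$ is \emph{linked} to $b\in B$ if a path leads from $a$ to $b$, and we require
\[
r(a,b)\leq h\quad\Longrightarrow\quad a\text{ is linked to }b\quad\Longrightarrow\quad r(a,b)\leq Kh.
\]
The \emph{size} of the system is its number of arcs.
\end{definition}

The stencil of a node is the set of its out-neighbors. Auxiliary nodes are shared by many stencils, so a small system can link a quadratic number of pairs.

Assume that we know a bound $\Gamma\geq\gap(p)$, with $\Gamma>0$. Choose a unit $\tau$ and a number of levels $J$ as follows:
\begin{equation}\label{eq:tau}
\frac{\Gamma}{4KnU}\leq\tau\leq\frac{\Gamma}{2KnU},\qquad J:=\lceil\log_2(8KnU)\rceil .
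\end{equation}
The \emph{sparse network} is obtained by replacing each block $A\times B$ with $J+2$ graphs, each having its own auxiliary nodes, of zero supply. For $0\leq j\leq J$, the graph of level $j$ is a stencil system of threshold $2^j\tau$ and stretch $K$. The graph of level $J+1$ links all of $A$ to all of $B$ through one auxiliary node. At level $j$ the arcs leaving $A$ have the integer cost
\[
w_0:=0,\qquad w_j:=2^{j-1}\quad(1\leq j\leq J+1),
\]
and the other arcs are free. The sparse network is acyclic. An \emph{optimal dual} for it is a function $\pi$ on its nodes such that $\pi(v)-\pi(u)$ is at most the cost of each arc $(u,v)$, with equality on the arcs used by an optimal flow.

\begin{proposition}[Contraction Property]\label{prop:contraction}
Let $p$ be admissible with $\gap(p)\leq\Gamma$, and let $\pi$ be an optimal dual for the sparse network. Then $p+\tau\pi$, restricted to $V$, is admissible and
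\[
\gap(p+\tau\pi)\leq\Big(1-\frac1{4K}\Big)\Gamma .
\]
Furthermore, an integral optimal flow of the sparse network can be converted, in time linear in the size of that network, into an integral flow $P$ of the block network such that $\pair Pc\leq\OPT+3K\Gamma$.
\end{proposition}

\begin{proof}
The proof is given in the appendix.
\end{proof}

\begin{center}
\begin{tabular}{l}
\hline
\textbf{OT-AS.} Input: a block network, a bound $\Gamma_0\geq\OPT$, a tolerance $0<\eta\leq\Gamma_0$.\\
\hline
\textbf{Set} $p:=0$ and $\Gamma:=\Gamma_0$.\\
\textbf{Repeat}\\
\quad Build the stencil systems of the potential $p$, and assemble the sparse network.\\
\quad Compute an integral optimal flow of this network, and an optimal dual $\pi$.\\
\quad \textbf{If} $3K\Gamma\leq\eta$ \textbf{then return} the flow $P$ of Proposition \ref{prop:contraction}.\\
\quad \textbf{Set} $p:=p+\tau\pi$ and $\Gamma:=(1-1/(4K))\,\Gamma$.\\
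\hline
\end{tabular}
\end{center}

The output costs at most $\OPT+\eta$, and the number of rounds is
\begin{equation}\label{eq:rounds}
\cO\big(K\log(3K\Gamma_0/\eta)\big).
\end{equation}
The stretch affects the number of rounds, but not the accuracy that can be reached. Everything thus depends on the cost of building the stencils, which is the subject of the next proposition.

Time is counted in the real RAM model, with the operations $+,-,\times,/,\sqrt{\cdot}$ and comparisons. The dimension $d\geq2$ is fixed. For $q\in\{1,2\}$ we set
\begin{equation}\label{eq:exponent}
e(d,q):=\frac{2D}{D+1},\qquad\text{where } D:=\Big\lfloor\frac{d+3-q}2\Big\rfloor .
\end{equation}
In particular $e(2,2)=1$ and $e(3,1)=e(3,2)=e(4,2)=4/3$. A block with ordered sides is \emph{Monge} if $c(a,b)+c(a',b')\leq c(a,b')+c(a',b)$ whenever $a\leq a'$ and $b\leq b'$.

\begin{proposition}\label{prop:stencils}
Consider a block with $n$ nodes, any admissible potential, and any threshold $h>0$. A stencil system can be built deterministically, with the following stretch and with the following bound on time and size.
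\begin{itemize}
\item[(i)] Monge block, with costs evaluated in constant time: stretch $2$, and bound $\cO(n\log n)$.
\item[(ii)] Cost $\|b-a\|$ in $\R^2$: stretch $2\lceil\log_2n\rceil+3$, and bound $n\log^{\cO(1)}n$.
\item[(iii)] Cost $\|b-a\|^q$ in $\R^d$, $q\in\{1,2\}$: stretch $2(d+3)$, and bound $n^{e(d,q)+o(1)}$.
\end{itemize}
\end{proposition}

We write $\cO^*(T)$ for a bound of the form $T\,n^{o(1)}(1+\log U)^{\cO(1)}$. Our main result is the following.

\begin{theorem}\label{th:plane}
Consider the geometric transportation problem in $\R^2$, with $q\in\{1,2\}$, and let $0<\ve\leq1$. An integral flow of cost at most $(1+\ve)\OPT$ can be computed deterministically in time
\[
\cO^*\big(n\log(2/\ve)\big).
\]
If $q=2$ and the points belong to $\{0,\dots,\Delta\}^2$, then an exactly optimal integral flow can be computed in time $\cO^*(n\log(2\Delta))$.
\end{theorem}

The first bound holds for arbitrary real coordinates, with no assumption on their spread. Since the input has to be read, the exponent of $n$ is optimal in both bounds. The next two results concern higher dimensions, and exact solutions for $q=1$.

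\begin{theorem}\label{th:higher}
\begin{itemize}
\item[(i)] Both statements of Theorem \ref{th:plane} hold in $\R^d$, with $n^{e(d,q)}$ in place of $n$.
\item[(ii)] Consider two non-negative integer measures of mass $U$ on the grid $\{1,\dots,m\}^d$. Let the cost be $\sum_{i=1}^d\theta(b_i-a_i)$, where $\theta:\{-m,\dots,m\}\to\{0,\dots,\Delta\}$ is convex, for instance $\theta(t)=t^2$. An exactly optimal transport plan can be computed deterministically in time $\cO^*(m^d\log(2\Delta))$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:random}
Let $n/2$ red and $n/2$ blue points be drawn independently in $[0,1]^2$, each according to its own density bounded by $\phi$. With probability at least $1-1/n$, the OT-AS finds an exactly optimal Euclidean bipartite matching, in time $n^{1+o(1)}\log(2\phi)$.
\end{corollary}

Let us compare these bounds with the best ones known to us. Exact planar bipartite matching was solved in time $\cO(n^{5/2}\log n)$ in \cite{V89}, then $\cO(n^{2+\delta})$ for any $\delta>0$ in \cite{AES99}, and $n^2\log^{\cO(1)}n$ in \cite{KMRSS20}. The last bound extends to general masses \cite{AFPVX17}.

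The closest earlier work is that of Sharathkumar and Agarwal \cite{SA12}. They reach a relative error $\ve$, for metric costs, with $(n\sqrt U+U)\log(2/\ve)$ weighted nearest neighbor operations, up to logarithmic factors in $n$ and $U$. For unit masses on $\{0,\dots,\Delta\}^2$ they solve the case $q=2$ exactly in time $\cO(n^{3/2+\delta}\log\Delta)$, and Sharathkumar \cite{S13} obtains a similar bound for $q=1$. For two random samples of a common planar distribution, Gattani, Raghvendra and Shirzadian \cite{GRS23} give an exact algorithm of exponent $7/4$. On a grid of $N$ points, the network of Auricchio et al.\ \cite{ABGV18} has $dN^{1+1/d}$ arcs, and it is the starting point of Theorem \ref{th:higher}(ii).

Several of our ingredients are classical. Improving a potential by solving a coarse problem on the reduced costs is the principle of cost scaling \cite{GT89}, and of the reduction from exact to approximate shortest paths in \cite{KS97}. Dense bipartite graphs are compressed within flow networks in \cite{FM95}, and this is combined with range searching and almost linear flow solvers in \cite{CCCK24}. The use of portals on a separator, one scale at a time, is reminiscent of Thorup's oracles for planar digraphs \cite{T04}. The main new ingredient is Proposition \ref{prop:stencils}: a geometric reduced cost can be compressed efficiently \emph{because it is non-negative}.

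Proposition \ref{prop:stencils} is proved in \S\ref{sec:stencils}. The two theorems and the corollary are deduced in \S\ref{sec:complexity}.

\begin{remark}[Limits of the results]
The algorithm is not strongly polynomial. For $q=1$, comparing two matchings means comparing sums of square roots, and the cost of the second best matching may be extremely close to $\OPT$. We therefore do not improve on \cite{S13} for the exact solution of worst case instances with $q=1$, nor on \cite{KMRSS20} for the exact solution with arbitrary real coordinates. The algorithm also relies on the flow solver of \cite{BCK23}, and we make no claim about its practical speed.
\end{remark}

\begin{remark}[Size of the numbers]
The exact statements do not depend on arithmetic with long numbers. Choose $\tau$ in \eqref{eq:tau} to be a power of two. The duals $\pi$ computed in \S\ref{sec:complexity} are integers bounded by a polynomial in $nU$, so all potentials are dyadic rationals with $\cO(\log(nU\Delta))$ bits. For $q=2$ and for Monge blocks, each geometric test has bounded degree, and involves a bounded number of input values and potentials.
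\end{remark}

\section{Construction of the stencils}\label{sec:stencils}

In this section we fix a block $A\times B$ with $n$ nodes, an admissible potential $p$, and a threshold $h>0$. A pair $(a,b)$ is called \emph{tight} if $r(a,b)\leq h$. If several graphs as in Definition \ref{def:stencil} have disjoint sets of auxiliary nodes, then their union links exactly the pairs which are linked by one of them. We may thus treat separately several products which cover the tight pairs.

The three constructions follow one pattern. We write the reduced cost, or a closely related function, as a sum of a few non-negative terms of a simple form. We then bound each term separately, which loses a factor equal to the number of terms.

\subsection{Boxes and Monge costs}

The auxiliary nodes are provided by range trees.

\begin{lemma}\label{lem:box}
Fix $k\geq1$, and consider $N\geq2$ objects, which are points and axis-parallel boxes of $\R^k$, possibly unbounded. In time $\cO(N\log^kN)$ one can build a directed graph which links each box to exactly the points it contains, by paths of two arcs through auxiliary nodes. The same holds with the reverse orientation.
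\end{lemma}

\begin{proof}
A $k$-dimensional range tree \cite[Chapter 5]{BCKO08} defines canonical subsets of the points. Each point belongs to $\cO(\log^kN)$ of them. The points in a box form a union of $\cO(\log^kN)$ canonical subsets, which are found in that time. Create a node for each canonical subset. Join each box to the subsets which it uses, and each subset to its elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stencils}(i)]
The reduced cost is Monge, since the potentials cancel in the defining inequality. Let $\sigma(b)$ be the smallest minimizer of $r(\cdot,b)$. The map $\sigma$ is non-decreasing, and is computed in linear time \cite{AKMSW87}. Write
\[
r(a,b)=r(\sigma(b),b)+r'(a,b).
\]
Both terms are non-negative. If $b<b'$ and $\sigma(b)\geq a$, then the Monge inequality gives
\[
r'(a,b)=r(a,b)-r(\sigma(b),b)\leq r(a,b')-r(\sigma(b),b')\leq r'(a,b').
\]
Symmetrically, $r'(a,b')\leq r'(a,b)$ if $b<b'$ and $\sigma(b')\leq a$. Hence $r'(a,\cdot)$ is non-increasing on the initial segment $\{\sigma<a\}$ of $B$, and non-decreasing on the final segment $\{\sigma\geq a\}$. The set $I_a:=\{b;\,r'(a,b)\leq h\}$ is therefore an interval, which is found by binary search.

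Using Lemma \ref{lem:box} with $k=1$, link each $a$ to those $b\in I_a$ which satisfy $r(\sigma(b),b)\leq h$. Tight pairs are linked, and linked pairs satisfy $r(a,b)\leq2h$.
\end{proof}

\subsection{The Euclidean cost in the plane}

We first assume that the vertical axis strictly separates $A$, on its left, from $B$, on its right, and that all abscissas are distinct. Number each set starting from the point farthest from the axis. Thus $a_i=(-s_i,y_i)$ with $s_1>s_2>\dots>s_m>0$, and the points $b_j$ are ordered likewise. Let $S$ be a compact interval of positive length containing all the ordinates. For $z\in S$, define
\[
f_i(z):=\|(0,z)-a_i\|+p(a_i),\qquad g_j(z):=\|b_j-(0,z)\|-p(b_j).
\]
The segment $[a_i,b_j]$ crosses $\{0\}\times S$, hence
\begin{equation}\label{eq:cross}
r(a_i,b_j)=\min_{z\in S}\,\big(f_i(z)+g_j(z)\big).
\end{equation}
We introduce the lower envelopes
\[
F_i:=\min\{f_1,\dots,f_i\},\qquad F:=F_m,
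\]
and we define $G_j$ and $G$ in the same way from the $g_j$. By \eqref{eq:cross}, the admissibility of $p$ implies
\begin{equation}\label{eq:FG}
F+G\geq0\quad\text{on }S.
\end{equation}

A continuous function on $S$ is called \emph{V-shaped} if its value at any inner point of a subinterval is strictly less than the larger of its values at the two ends. Equivalently, it is strictly decreasing and then strictly increasing, one of these parts being possibly absent. Its sublevel sets are intervals, and it takes each value at most twice. The maximum of finitely many V-shaped functions is V-shaped.

\begin{lemma}\label{lem:V}
For $i<j$, the functions $f_j-f_i$ and $f_j-F_i$ are V-shaped. The same holds for $g_j-g_i$ and $g_j-G_i$.
\end{lemma}

\begin{proof}
One has $f_i'(z)=\psi((z-y_i)/s_i)$, where $\psi(t):=t/\sqrt{1+t^2}$ is strictly increasing. Thus $(f_j-f_i)'(z)$ has the sign of
\[
\frac{z-y_j}{s_j}-\frac{z-y_i}{s_i}.
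\]
This is an affine function of positive slope, since $s_j<s_i$. Hence $f_j-f_i$ is V-shaped, and so is $f_j-F_i=\max_{l\leq i}(f_j-f_l)$. The proof for $B$ is identical.
\end{proof}

The lemma does not apply to $f_i-F$, because $F$ also involves points closer to the axis than $a_i$. The set $\{f_i-F\leq h\}$ may in fact have many components, for many indices $i$. We therefore split $F_i-F$ into terms which are shared by many indices.

Let $L:=\lceil\log_2n\rceil$. Consider a binary tree of height at most $L$ whose leaves are $1,\dots,m$, in this order. The leaves below a node form a \emph{range} $(u,v]=\{u+1,\dots,v\}$. The sum of the lengths of all ranges is $\cO(n\log n)$. For $1\leq i\leq m$, let $\mathcal R_i$ be the set of ranges of the right siblings met on the path from leaf $i$ to the root. There are at most $L$ of them, they satisfy $u\geq i\geq1$, and they partition $(i,m]$. Define $\mathcal R'_j$ likewise for $B$. By telescoping,
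\begin{equation}\label{eq:split}
f_i+g_j=(f_i-F_i)+\sum_{(u,v]\in\mathcal R_i}(F_u-F_v)+(F+G)+\sum_{(u,v]\in\mathcal R'_j}(G_u-G_v)+(g_j-G_j).
\end{equation}
All the terms in parentheses are non-negative on $S$, by \eqref{eq:FG} and the definition of the envelopes.

\begin{lemma}[Portals]\label{lem:portals}
There is a set $Z\subset S$ of $\cO(n\log n)$ points, on which $F+G\leq h$, with the following property. For each tight pair $(a_i,b_j)$ there is $z\in Z$ at which every term in parentheses in \eqref{eq:split} is at most $h$.
\end{lemma}

\begin{proof}
We describe the closed set on which each term is at most $h$.
\begin{itemize}
\item The set $I_i:=\{f_i-F_i\leq h\}$ equals $S$ for $i=1$, and equals $\{f_i-F_{i-1}\leq h\}$ for $i\geq2$. By Lemma \ref{lem:V} it is an interval, possibly empty.
\item For a range $(u,v]$ with $u\geq1$, one has
\begin{equation}\label{eq:holes}
\{F_u-F_v\leq h\}=S\setminus\bigcup_{u<l\leq v}\{f_l-F_u<-h\}.
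\end{equation}
By Lemma \ref{lem:V}, this removes at most $v-u$ intervals from $S$.
\item Two of the functions $f_i$ coincide at two points at most, so the envelope $F$ has at most $2m-1$ pieces \cite{SA95}. The analogous bound holds for $G$. The sum $F+G$ is convex on each piece of the common subdivision. Hence $\{F+G\leq h\}$ is a union of $\cO(n)$ intervals.
\end{itemize}
The terms associated to $B$ are treated in the same way, and we denote $I'_j:=\{g_j-G_j\leq h\}$. In total, $\cO(n\log n)$ intervals have been introduced. Let $Z$ consist of their endpoints and of those of $S$, keeping only the points where $F+G\leq h$.

Let $(a_i,b_j)$ be tight, and let $E\subset S$ be the set where all the terms of \eqref{eq:split} are at most $h$. This set is compact. It contains the minimizer in \eqref{eq:cross}, since there the terms are non-negative and have sum at most $h$. The smallest element of $E$ is either an endpoint of $S$, or a boundary point of one of the finitely many closed sets whose intersection is $E$. It therefore belongs to $Z$.
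\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stencils}(ii)]
\emph{Separated case.} For $z\in Z$, let $t(z)$ be the least $i$ such that $F_i(z)-F(z)\leq Lh$. Since $F_i(z)$ is non-increasing in $i$, this inequality holds exactly when $i\geq t(z)$. Define $t'(z)$ likewise from the $G_j$. We take the portals as auxiliary nodes, and apply Lemma \ref{lem:box} twice with $k=2$, in such a way that
\begin{align*}
a_i\text{ reaches }z\quad&\Longleftrightarrow\quad(z,t(z))\in I_i\times[1,i],\\
z\text{ reaches }b_j\quad&\Longleftrightarrow\quad(z,t'(z))\in I'_j\times[1,j].
\end{align*}
The resulting graph has $\cO(n\log^3n)$ arcs, and its paths have at most four arcs.

Let $(a_i,b_j)$ be tight, and let $z$ be given by Lemma \ref{lem:portals}. Then $z\in I_i$. In addition $F_i(z)-F(z)$ is a sum of at most $L$ terms bounded by $h$, so $t(z)\leq i$. Thus $a_i$ reaches $z$, and likewise $z$ reaches $b_j$. Conversely, if $a_i$ is linked to $b_j$ through $z$, then
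\[
r(a_i,b_j)\leq(f_i-F)(z)+(F+G)(z)+(g_j-G)(z)\leq(L+1)h+h+(L+1)h .
\]
The stretch is therefore $2L+3$.

\emph{Construction time.} Compute the lower envelope of the functions of each range, by merging along the tree. Each envelope has linear size, so this takes time $\cO(n\log n)$. Every $F_u$ is the minimum of $\cO(\log n)$ stored envelopes, whose ranges lie in $(0,u]$. It is thus evaluated in time $\cO(\log^2n)$, and $t(z)$ is found by binary search in time $\cO(\log^3n)$.

For $l>u$, a sublevel set of $f_l-F_u$ is the intersection of the corresponding sublevel sets of $f_l-\Phi$, where $\Phi$ runs over these stored envelopes. Each $f_l-\Phi$ is V-shaped. A binary search on the breakpoints of $\Phi$ locates its minimum, and two more locate the ends of the sublevel set. Within a single piece, the minimizer is given by the affine function in the proof of Lemma \ref{lem:V}, and the ends are given by a quadratic equation. Each interval $I_i$, and each interval in \eqref{eq:holes}, is thus computed in time $\cO(\log^2n)$. The set $\{F+G\leq h\}$ requires one quadratic equation per piece. The total time is $n\log^{\cO(1)}n$.

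\emph{General case.} After a rotation, distinct points have distinct abscissas. Indeed the form $x+\alpha y$ separates them for all small $\alpha>0$, and a suitable $\alpha$ is found by sorting. Cut the set of locations into two halves by a vertical line which avoids them. Apply the separated case to the points of $A$ on the left and those of $B$ on the right. Apply it again, after a reflection, to the points of $A$ on the right and those of $B$ on the left. Then recurse within each half.

This treats all pairs of distinct locations, and multiplies the time by $\cO(\log n)$. The remaining pairs, for which $a$ and $b$ have the same location, are fewer than $n$. We join them by a direct arc when they are tight.
\end{proof}

\subsection{The quadratic cost, and higher dimensions}

A function $Q$ on $A\times B$ is \emph{bi-affine in dimension $k$} if $Q(a,b)=\beta(u_a,v_b)$, for given points $u_a,v_b\in\R^k$ and a given function $\beta$ which is affine in each argument. We use two standard results, in which $k\geq 2$ is fixed.
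\begin{itemize}
\item \emph{Nets} \cite{Ma95}. Given $N$ points of $\R^k$, possibly repeated, and $\rho\geq2$, one can select $\cO(\rho\log\rho)$ of them deterministically in time $N\rho^{\cO(1)}$, so that every open half-space containing more than $N/\rho$ of the points contains a selected one.
\item \emph{Triangulations} \cite{C88,Ma02}. A polytope of $\R^k$ defined by $N$ inequalities has a triangulation with $\cO(N^{\lfloor k/2\rfloor})$ simplices, computable in time $N^{\cO(1)}$. If the polytope has lower dimension, then so do the simplices.
\end{itemize}
The recursion in the next proof is that of Clarkson \cite{C88}, with the two sides exchanging their roles; it yields the same exponent as for bichromatic closest pairs \cite{AESW91}. What we draw from it is a non-negative factorization of the pairs which the recursion leaves behind.

\begin{lemma}\label{lem:factor}
Let $Q\geq0$ be bi-affine in dimension $k\geq2$, and let $D:=\lfloor k/2\rfloor$. In time $n^{2D/(D+1)+o(1)}$ one can list products $A'\times B'$ which partition $A\times B$, together with a representation
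\begin{equation}\label{eq:factor}
Q(a,b)=\sum_{l=0}^k\lambda_l(a)\,\sigma_l(b),\qquad\lambda_l\geq0,\quad\sigma_l\geq0,
\end{equation}
on each of them. The sum of $\#A'+\#B'$ over the products obeys the same bound.
\end{lemma}

\begin{proof}
Let $\rho:=\lceil\log_2n\rceil+2$. We first describe one step, applied to subsets $A_0\subset A$ and $B_0\subset B$. Choose a net $R\subset B_0$ for the points $v_b$, with parameter $(k+1)\rho$. Let $\Pi$ be the set of those $u$, in a fixed box containing all the $u_a$, which satisfy $\beta(u,v_b)\geq0$ for all $b\in R$. Since $Q\geq0$, the polytope $\Pi$ contains every $u_a$. Triangulate it with $\cO((\rho\log\rho)^D)$ simplices, and assign each $a\in A_0$ to one simplex containing $u_a$.

For a simplex $T$, let $A_T$ be the set of points assigned to it. Let $B_T$ be the set of $b\in B_0$ such that $\beta(\cdot,v_b)$ is negative at some vertex of $T$. The vertices lie in $\Pi$, so by the choice of $R$ each accounts for at most $\#B_0/((k+1)\rho)$ such points. Hence $\#B_T\leq\#B_0/\rho$.

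On $A_T\times(B_0\setminus B_T)$ the representation \eqref{eq:factor} holds. Indeed, take for $\lambda_l(a)$ the barycentric coordinates of $u_a$ in $T$, and for $\sigma_l(b)$ the values of $\beta(\cdot,v_b)$ at the vertices, adding null terms if necessary. We list this product, and keep $A_T\times B_T$ as a subproblem. The step takes time $\rho^{\cO(1)}(\#A_0+\#B_0)$.

Now assume that $\#A_0,\#B_0\leq s$, where $s>1$ is a power of $\rho^{D+1}$. Perform one step, and cut each $A_T$ into groups of at most $s/\rho^D$ points. This adds at most $\rho^D$ subproblems, and each subproblem now has sides of size at most $s/\rho^D$ and $s/\rho$. Apply to each of them a second step, with the roles of $A$ and $B$ exchanged, and cut the resulting subsets of $B$ into groups of at most $s/\rho^{D+1}$ points. We are left with at most $M\rho^{2D}$ subproblems, where $M=\cO(\log^{2D}\rho)$, and both of their sides have size at most $s/\rho^{D+1}$. We recurse until $s=1$, in which case \eqref{eq:factor} is trivial.

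Start from $s=\rho^{(D+1)j}$, where $j:=\lceil\log n/((D+1)\log\rho)\rceil$. Since $2D\geq D+1$, the time spent at any depth $i\leq j$ is at most
\[
(M\rho^{2D})^i\,\rho^{(D+1)(j-i)+\cO(1)}\leq M^j\rho^{2Dj+\cO(1)}\leq M^j\rho^{\cO(1)}\,n^{2D/(D+1)} .
\]
Finally $j\log M=o(\log n)$, so that $(j+1)M^j\rho^{\cO(1)}=n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stencils}(iii)]
\emph{Case $q=2$.} The reduced cost
\[
r(a,b)=\big(\|a\|^2+p(a)\big)+\big(\|b\|^2-p(b)\big)-2\pair ab
\]
is non-negative, and bi-affine in dimension $k=d+1$, with $u_a:=(a,\|a\|^2+p(a))$ and $v_b:=(b,\|b\|^2-p(b))$. On each product given by Lemma \ref{lem:factor}, link $a$ to $b$ when $\lambda_l(a)\sigma_l(b)\leq h$ for all $l$. This condition states that the point $(\lambda_l(a))_l$ lies in the box $\prod_l[0,h/\sigma_l(b)]$, where $h/0=\infty$. It is thus realized by Lemma \ref{lem:box}. Tight pairs are linked, and linked pairs satisfy $r(a,b)\leq(d+2)h$.

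\emph{Case $q=1$.} Write $t:=p(b)-p(a)$, so that $r=\|b-a\|-t$. We first link $a$ to $b$ when $\|b-a\|_\infty\leq h$ and $|t|\leq h$, which is a box condition in $\R^{d+1}$. This links all tight pairs with $t\leq0$, and only pairs with $r\leq(\sqrt d+1)h$.

Next sort the nodes by their potential, and halve the list recursively. This covers the pairs with $t>0$ by products $A_0\times B_0$, each equipped with a number $p_0$ such that $p\leq p_0$ on $A_0$ and $p\geq p_0$ on $B_0$. At depth $i$ there are at most $2^i$ products, with at most $\lceil n/2^i\rceil$ nodes each. On such a product $t\geq0$, hence
\[
Q(a,b):=\|b-a\|^2-t^2=r\,(r+2t)\geq0 .
\]
This function is bi-affine in dimension $k=d+2$, with $u_a:=(a,p(a),\|a\|^2-p(a)^2)$ and $v_b$ given by the same formula. Apply Lemma \ref{lem:factor} to it, and set
\[
h_a:=h^2+4h\,(p_0-p(a)),\qquad h_b:=h^2+4h\,(p(b)-p_0).
\]
Link $a$ to $b$ if $\lambda_l(a)\sigma_l(b)\leq h_a$ for all $l$, and also if $\lambda_l(a)\sigma_l(b)\leq h_b$ for all $l$. These are box conditions on the points $(\lambda_l(a)/h_a)_l$ and $(\lambda_l(a))_l$ respectively.

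A tight pair satisfies $Q\leq h^2+2ht=(h_a+h_b)/2$, hence it is linked. Conversely, with $K:=2(d+3)$, a linked pair satisfies
\[
r(r+2t)=Q\leq(d+3)(h^2+4ht)\leq Kh\,(Kh+2t),
\]
and therefore $r\leq Kh$. Summing the construction times over the $\cO(\log n)$ depths gives $n^{e(d,1)+o(1)}$, since $e(d,1)\geq1$.
\end{proof}

\section{Overall complexity}\label{sec:complexity}

We estimate the cost of one round of the OT-AS, then the number of rounds, and finally the accuracy needed to solve a random instance exactly.

\subsection{Cost of a round}

The sparse networks are solved by the following result of van den Brand et al., which derandomizes \cite{CKLPPS22}.

\begin{theorem}[\cite{BCK23}]\label{th:flow}
Consider a directed graph with $m$ arcs, whose supplies, capacities and costs are integers of absolute value at most $W\geq2$. An integral minimum cost flow can be computed deterministically in time $m^{1+o(1)}\log^2W$.
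\end{theorem}

\begin{lemma}\label{lem:round}
Assume that, for any threshold, stencil systems of stretch $K=\cO(\log n)$ for all the blocks can be built in total time $T$. Assume also that $n\leq T\leq n^{\cO(1)}$, and that $T$ bounds the sum of $\#A+\#B$ over the blocks. Then a round of the OT-AS takes time $\cO^*(T)$.
\end{lemma}

\begin{proof}
The sparse network has $\cO(JT)$ arcs, with $J=\cO(\log(nU))$, and its costs are at most $2^J\leq16KnU$. It is acyclic, so giving the capacity $U$ to every arc does not restrict the flows. Theorem \ref{th:flow} provides an optimal flow in time $\cO^*(T)$.

It remains to find an optimal dual. Form the residual graph, which contains all the arcs, and the reverse of each arc used by the flow with the opposite cost. By optimality it has no negative cycle. Add a root, joined to every node by a free arc. The distances $\pi$ from the root form an optimal dual.

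These distances are obtained by a second application of Theorem \ref{th:flow}. Let the root send one unit to every other node, all capacities being equal to the number of nodes. Each such flow costs at least $\sum_v\pi(v)$, with equality exactly when every arc $(u,v)$ that it uses has cost $\pi(v)-\pi(u)$. A shortest path tree achieves equality, hence so does the computed flow. The arcs used by that flow lead from the root to every node, and a traversal of them yields $\pi$.
\end{proof}

\subsection{Number of rounds}

A relative error bound requires a rough estimate of $\OPT$, which a standard spanning tree argument provides.

\begin{lemma}\label{lem:init}
For the geometric transportation problem in $\R^d$, one can find in time $\cO(n\log n)$ either a flow of zero cost, or a number $\ell>0$ such that
\[
(\ell/2)^q\leq\OPT\leq U(n\ell)^q .
\]
\end{lemma}

\begin{proof}
Give each location its net supply. If all net supplies vanish, then no mass needs to move. Otherwise, build a graph on the locations with $\cO(n)$ edges, whose path lengths approximate the Euclidean distances within a factor $2$ \cite{CK93}. Compute a minimum spanning tree of this graph. Call a tree edge \emph{unbalanced} if its removal leaves two parts of non-zero net supply. Such an edge exists, and we let $\ell$ be the greatest length of an unbalanced edge.

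At least one unit of mass must cross the cut defined by this edge. All graph edges across the cut have length at least $\ell$, so the two parts are at distance at least $\ell/2$. This gives the lower bound.

The tree edges longer than $\ell$ are balanced, so removing them all leaves components of zero net supply. These components have diameter at most $n\ell$. Moving the mass within them gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:plane} and \ref{th:higher}(i)]
Run the OT-AS with $\Gamma_0:=U(n\ell)^q$ and $\eta:=\ve(\ell/2)^q$. The output costs at most $(1+\ve)\OPT$. By \eqref{eq:rounds}, there are $\cO(\log n\,\log(nU/\ve))$ rounds.

We use Proposition \ref{prop:stencils}(ii) if $d=2$ and $q=1$, and Proposition \ref{prop:stencils}(iii) otherwise. By Lemma \ref{lem:round}, each round takes time $\cO^*(n)$ in the plane, since $e(2,2)=1$, and $\cO^*(n^{e(d,q)})$ in general.

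If $q=2$ and the points lie in $\{0,\dots,\Delta\}^d$, take instead $\Gamma_0:=dU\Delta^2$ and $\eta:=1/2$. The cost of the output and $\OPT$ are integers which differ by at most $1/2$, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:higher}(ii)]
As in \cite{ABGV18}, take $d+1$ copies of the grid, so that $n=(d+1)m^d$. Place the supplies on copy $0$ and the demands on copy $d$. Join $x$ in copy $i-1$ to $y$ in copy $i$ when they agree except possibly in coordinate $i$, with the cost $\theta(y_i-x_i)$. There is exactly one path from $a$ in copy $0$ to $b$ in copy $d$, and it costs $\sum_i\theta(b_i-a_i)$. Decomposing an optimal flow into paths therefore gives an optimal transport plan.

The arcs form $dm^{d-1}$ blocks with $2m$ nodes each, one for each axis-parallel line of the grid. These blocks are Monge, since $\theta$ is convex. We conclude by Proposition \ref{prop:stencils}(i) and Lemma \ref{lem:round}, with $\Gamma_0:=dU\Delta$ and $\eta:=1/2$.
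\end{proof}

\subsection{Random inputs}

The argument below is a geometric form of the isolation lemma \cite{MVV87}.

\begin{proof}[Proof of Corollary \ref{cor:random}]
Let $\xi:=1/(14\phi n^4)$, and apply Theorem \ref{th:plane} with $\ve:=\xi^4/n$. Since $\OPT\leq n$, the output costs at most $\OPT+\xi^4$. Suppose that it is not optimal. Then some red point $a$ has a partner $b$ in an optimal matching, and a different partner $b'$ in the output. Let $C_b$ denote the optimal cost once $a$ and $b$ are removed, and define $C_{b'}$ likewise. Both $\|a-b\|+C_b$ and $\|a-b'\|+C_{b'}$ lie in $[\OPT,\OPT+\xi^4]$, so
\begin{equation}\label{eq:tie}
\big|\,\|a-b\|-\|a-b'\|+C_b-C_{b'}\big|\leq\xi^4 .
\end{equation}

We bound the probability of \eqref{eq:tie} for a fixed triple of indices. The event $\|b-b'\|<\xi$ has probability at most $\pi\phi\xi^2$. Outside this event, condition on all the points except $a$, which fixes $C_b$ and $C_{b'}$. The points of the square within distance $\xi$ of the line $(bb')$ cover an area at most $2\sqrt2\,\xi$.

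Consider a chord of the square parallel to this line, at distance $s\geq\xi$ from it. The derivative of $a\mapsto\|a-b\|-\|a-b'\|$ along the chord has constant sign, and its absolute value is
\[
\int_{[b,b']}\frac{s^2}{\|a-y\|^3}\,dy\geq\frac{\xi^3}{2^{3/2}} .
\]
Hence \eqref{eq:tie} holds on a part of the chord of length at most $2^{5/2}\xi$. These parts cover an area at most $8\xi$. Altogether, \eqref{eq:tie} has probability at most $(\pi+2\sqrt2+8)\phi\xi\leq n^{-4}$. There are fewer than $n^3$ triples, which concludes the proof.
\end{proof}

\section*{Conclusion}

We have shown that planar optimal transport, for the Euclidean and the quadratic cost, can be solved in almost linear time per bit of accuracy. The solution is exact for the quadratic cost on integer points, and with high probability for the Euclidean cost on random points of bounded density. The gain comes from rebuilding the stencils at each round, so that they follow the anisotropy of the reduced cost. The method leaves open the exact problem for arbitrary real coordinates, non-bipartite matching, and the optimality of the exponent $4/3$ in dimension three.

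\appendix
\section*{Appendix: Proof of Proposition \ref{prop:contraction}}

For an arc $(a,b)$ of the block network, let $j$ be the lowest level at which $a$ is linked to $b$, and set $\hat r(a,b):=\tau w_j$. If $j\geq1$, then the pair is not linked at level $j-1$, so $r(a,b)>2^{j-1}\tau$. If $j\leq J$, then $r(a,b)\leq K2^j\tau$. Recalling that $w_0=0$ and $r\geq0$, we obtain
\begin{equation}\label{eq:sandwich}
\hat r\leq r\ \text{ on all arcs},\qquad r\leq2K\hat r+K\tau\ \text{ on the arcs for which }j\leq J .
\end{equation}

Let $\gamma:=\min_P\pair P{\hat r}$, the minimum being over the flows of the block network. By \eqref{eq:sandwich}, we have $\gamma\leq\gap(p)\leq\Gamma$. Any flow $P$ can be routed in the sparse network at cost $\pair P{\hat r}/\tau$, by using the lowest available level for each pair.

Conversely, consider an integral optimal flow of the sparse network. Decompose its restriction to each level of each block $A\times B$ into paths from $A$ to $B$. Each path extracted has at most four arcs and exhausts one of them, so this takes linear time. Replacing each path with the arc between its endpoints gives an integral flow $P$ of the block network, and $\pair P{\hat r}/\tau$ is at most the cost of the sparse flow. The sparse network therefore has the optimal cost $\gamma/\tau$, and $\pair P{\hat r}=\gamma$.

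An arc for which $j=J+1$ satisfies $\hat r=2^J\tau\geq2\Gamma>\gamma$, by \eqref{eq:tau}. The integral flow $P$ thus uses no such arc. Combining \eqref{eq:sandwich} and \eqref{eq:tau} with $\sum P(a,b)\leq nU$, we get
\begin{equation}\label{eq:key}
\gap(p)\leq\pair Pr\leq2K\gamma+K\tau nU\leq2K\gamma+\Gamma/2 .
\end{equation}
The right hand side is at most $3K\Gamma$, so \eqref{eq:excess} gives the announced bound on $\pair Pc$.

We now turn to the potential. Summing the dual inequalities along a path of lowest level from $a$ to $b$ gives
\[
\tau\big(\pi(b)-\pi(a)\big)\leq\hat r(a,b)\leq r(a,b),
\]
hence $p+\tau\pi$ is admissible. The dual inequalities are equalities on the arcs used by an optimal flow, so the optimal cost of the sparse network is $-\sum_v\mu(v)\pi(v)$. This quantity thus equals $\gamma/\tau$, and \eqref{eq:gap} shows that $\gap(p+\tau\pi)=\gap(p)-\gamma$. Using \eqref{eq:key} to bound $\gamma$ from below, we conclude that
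\[
\gap(p+\tau\pi)\leq\Big(1-\frac1{2K}\Big)\gap(p)+\frac\Gamma{4K}\leq\Big(1-\frac1{4K}\Big)\Gamma .\qquad\square
\]

\end{document}
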